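\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\om}{\omega}
\newcommand{\Th}{\Theta}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\vv}{\mathrm v}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Compact quaternionic K\"ahler orbifolds\\ of negative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct infinitely many compact four--dimensional quaternionic K\"ahler orbifolds of negative scalar curvature which are not locally symmetric. They are weighted blow--ups of hyperbolic orbifolds. The metrics come from a general existence theorem: a compact four--orbifold is anti--self--dual Einstein if a certain Dirac index vanishes and it carries a negative definite connection satisfying an explicit pointwise pinching condition.
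\end{abstract}

\section{Introduction}

Among the groups of Berger's list, $Sp(n)Sp(1)$ is the only one which is not known to be the holonomy group of a compact manifold other than a locally symmetric space. The corresponding metrics are called quaternionic K\"ahler. In dimension four this name is given to Einstein metrics with one half of the Weyl tensor equal to zero. We choose the orientation so that $W^+=0$ and call such metrics \emph{anti--self--dual Einstein}.

For positive scalar curvature the situation is now understood. Proofs of the LeBrun--Salamon conjecture, which says that compact manifolds of this kind are symmetric, have recently appeared \cite{OpenAI,HLW}. On the other hand, Galicki and Lawson \cite{GL} found many non--symmetric compact \emph{orbifolds}, already in dimension four.

For negative scalar curvature there are many complete examples of infinite volume, such as those of LeBrun \cite{LeBrun} and of Calderbank and Singer \cite{CS}. An important source is the correspondence of Haydys \cite{Haydys} between hyperK\"ahler and quaternionic K\"ahler manifolds with circle actions. Cort\'es, R\"oser and Thung \cite{CRT} used it to obtain locally inhomogeneous manifolds with two ends, one of which has finite volume. However, a compact space of negative Ricci curvature has no Killing fields, so that it cannot be produced by the correspondence. Nor can a new example be obtained by deforming a locally symmetric one \cite{Horan}. The Einstein four--manifolds of Anderson \cite{A3} and of Fine and Premoselli \cite{FPr} have zero signature and are not anti--self--dual. To our knowledge no compact non--symmetric example was known, even among orbifolds.

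In this paper we construct such orbifolds. The main result is Theorem~\ref{Thm_Examples}: \emph{there are infinitely many compact four--orbifolds which carry an anti--self--dual Einstein metric of negative scalar curvature and no locally symmetric metric.} These orbifolds are not covered by manifolds. The problem remains open for smooth manifolds, and in dimensions greater than four.

We use Pleba\'nski's description of anti--self--dual Einstein metrics by $SO(3)$--connections, in the form given by Fine and Panov \cite{FP,Fine}. A definite connection determines a metric and a trace--free symmetric tensor $\Th$, and the metric is anti--self--dual Einstein if $\Th=0$. Fine showed that the linearised equation is a Dirac equation. In Theorem~\ref{Thm_Existence} we solve the equation $\Th=0$ whenever the index of this operator vanishes and there is a negative definite connection with $|\Th|<0.27$. Nothing is assumed about the derivatives of $\Th$, the Weyl tensor, the diameter or the injectivity radius. This matters because our examples contain no small parameter.

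The solution is found by minimising a weighted Lipschitz norm of $\Th$. The weight depends on the metric and forces $\Th$ to vanish wherever unit balls have small volume. A collapse would therefore have to take place in an anti--self--dual Einstein region, and there we exclude it with the help of the momentum maps of the local Killing fields. Section~\ref{Sec_Definite} contains the local and the linear theory, Section~\ref{Sec_Compactness} the compactness results, and Section~\ref{Sec_Existence} the variational argument. The examples are described in Section~\ref{Sec_Examples}.

\section{Definite connections}\label{Sec_Definite}

Let $M$ be a compact connected oriented effective four--orbifold and $E\to M$ an oriented Euclidean orbibundle of rank three. We identify $\mathfrak{so}(E)$ with $E$ by the vector product, so that the curvature of a connection $A$ is given by $F_1=dA_1+A_2\wedge A_3$ and its cyclic permutations. The connection is \emph{definite} if the matrix $F_i\wedge F_j$ is positive definite. There is then a unique metric $g$ such that
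\begin{equation*}
F_i=\sum_jP_{ij}\,\om_j,\qquad \om_i\in\Lambda^+_g,\qquad \om_i\wedge\om_j=2\delta_{ij}\vol_g,
\end{equation*}
with $P$ symmetric, positive and of trace $3$. The forms $\om_i=g(I_i\cdot,\cdot)$ identify $E$ with $\Lambda^+$. The connection is \emph{negative} if $I_1I_2=I_3$. Put
\begin{equation*}
\Th=P-1,\qquad |\Th|^2=\sum\Th_{ij}^2 .
\end{equation*}
The operator norm of $\Th$ is at most $\sqrt{2/3}\,|\Th|$. Since $\sum F_i\wedge F_i\ge6\vol_g$, the volume of $g$ is bounded by a characteristic number of $M$.

For $q>4$ let $\cA_q$ be the set of negative definite connections with $A,F\in W^{1,q}$ and $|\Th|\le0.28$. We write $\nabla$ for the derivative defined by $A$ on $E$ and by the Levi--Civita connection on tensors. Unmarked norms $\|\cdot\|$ are $L^2$--norms.

\subsection{Ricci curvature}

\begin{lem}\label{Lem_Ricci}
Let $A\in\cA_q$ and $\gamma=|\nabla\Th|$.

{\rm(a)} One has $\Ric=\dv\mathsf T+\mathsf S$ with $|\mathsf T|\le C\gamma$ and $|\mathsf S|\le C(1+\gamma^2)$. On an open set where $\Th=0$ the metric is anti--self--dual, $\Ric=-3g$, and $A$ is the Levi--Civita connection.

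{\rm(b)} If $A$ is smooth and $|\Th|\le0.27$, then
\begin{equation*}
|\nabla^2\Th|^2+\Ric(\nabla\Th,\nabla\Th)\ge-(21+72|\Th|)\gamma^4-3\gamma^2 .
\end{equation*}
\end{lem}

\begin{proof}
The Levi--Civita connection $D=A+T$ on $\Lambda^+$ is characterised by $d_D\om=0$, see \cite{Fine}. The Bianchi identity $d_A(P\om)=0$ turns this condition into $I_3T_2-I_2T_3=\tau_1$ and its cyclic permutations, where
\begin{equation*}
\tau=P^{-1}\mathsf c(\nabla\Th),\qquad \mathsf c(\nabla\Th)_i=\sum_jI_j\nabla\Th_{ij}.
\end{equation*}
Since $I_1\tau_1=-I_2T_2-I_3T_3$, the map $\tau\mapsto T$ is $D$--parallel and has norm $1$. For a triple $v$ of 1--forms the symmetric part of $(I_jv_i)$ has squared norm $\frac12(5|v|^2-|\sum I_iv_i|^2)$. Hence the adjoint of $\mathsf c$, and $\mathsf c$ itself, have norm at most $\sqrt{5/2}$. With $x=|\Th|$ and $k=(1-\sqrt{2/3}\,x)^{-1}$ we get $|T|\le\sqrt{5/2}\,k\gamma$.

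The curvature of $D$ is $R_1=F_1+(d_DT)_1-T_2\wedge T_3$ etc., and $\Ric(X,X)=-\sum R_i(X,I_iX)$. This gives (a). For a unit vector $X$ it also gives
\begin{equation*}
\Ric(X,X)\ge-3-\sqrt6\,|DT|-|T|^2/\sqrt2 .
\end{equation*}
A unit vector of $E$ acts on symmetric tensors with norm $2$. Thus $|D\Th|\le\gamma+2x|T|$ and $|D\nabla\Th|\le|\nabla^2\Th|+2\gamma|T|$. From $D\tau=P^{-1}(\mathsf c(D\nabla\Th)-D\Th\cdot\tau)$ we obtain
\begin{equation*}
|DT|\le\sqrt{5/2}\,k|\nabla^2\Th|+\bigl(5+\sqrt{5/3}\,(1+\sqrt{10}\,xk)\bigr)k^2\gamma^2 .
\end{equation*}
Therefore $\Ric\ge-3-\sqrt{15}\,k|\nabla^2\Th|-(17.2+10xk)k^2\gamma^2$. Completing the square gives (b) with the coefficient $(21+10xk)k^2$. This is a convex function of $x$, equal to $21$ at $0$ and less than $40.3$ at $0.27$. Hence it is at most $21+72x$.
\end{proof}

\subsection{Infinitesimal deformations}

Denote by $S^k_\pm$ the symmetric powers of the spin bundles. The twisted Dirac operators
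\begin{equation*}
\cD_j:\ \Gamma(S_+\otimes S_+^{2j-1})\to\Gamma(S_-\otimes S_+^{2j-1})
\end{equation*}
are defined without a spin structure. We put $\ind(M)=\ind\cD_2$. For a manifold this number is $5\chi+7\,\mathrm{sign}$. The case $\Th=0$ of the next lemma goes back to \cite{Horan,Fine}.

\begin{lem}\label{Lem_Linear}
Let $\ind(M)=0$ and $A\in\cA_q$. For any trace--free symmetric $\varphi\in W^{1,q}$ there is a variation $\dot A=a$, linear in $\varphi$ and with $a,d_Aa\in W^{1,q}$, such that
\begin{equation*}
\dot\Th=\varphi,\qquad \|a\|\le C\|\varphi\|,\qquad \bigl\||\dot g|_{op}\bigr\|\le2.4\,\|\varphi\| .
\end{equation*}
Here $C$ is an absolute constant and $|\cdot|_{op}$ is the pointwise operator norm.
\end{lem}

\begin{proof}
Consider $a\in\Omega^1(E)$ with $\sum a_i\wedge F_i=0$, and write $d_Aa=L\om+P\sigma\om^-$, where $\om^-$ is a frame of $\Lambda^-$ normalised like $\om$. Differentiating the constraint gives $\tr(LP)=0$. Thus $a\mapsto L$ is an operator between bundles of rank eight. It is elliptic: if $(\xi\wedge a_i)^+=0$, then $a_i=c_i\xi$, and the constraint gives $c_i=0$. Deforming $P$ to $1$ we obtain an invertible $SO(4)$--equivariant symbol from $S_-\otimes S^3_+$ to $S^4_+\oplus S_+^2$. Up to non--zero factors on the two summands this is the symbol of $\cD_2^*$. Hence the index is zero.

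Let $P=\mathrm{diag}(p_1,p_2,p_3)$ at a point and $v_i=p_iI_ia_i$. The constraint reads $v_1+v_2+v_3=0$. By Stokes' theorem $\int\sum (d_Aa)_i\wedge(d_Aa)_i=-2\int\sum_{cyc}F_1\wedge a_2\wedge a_3$, that is,
\begin{equation}\label{Eq_Stokes}
2\|L\|^2-2\|P\sigma\|^2=-\int\frac{2}{\det P}\sum_{cyc}p_1^2\langle v_2,v_3\rangle
=\int\frac1{\det P}\sum_{cyc}(p_2^2+p_3^2-p_1^2)|v_1|^2 .
\end{equation}
Since $0.77<p_i<1.23$ and $p_2^2+p_3^2\ge(3-p_1)^2/2$, the right hand side is at least $\|a\|^2/C$. So our operator is injective, and therefore invertible.

Now solve $L=\varphi+cP$ with $c=-\langle\varphi,\Th\rangle/\tr P^2$. This $L$ is the projection of $\varphi$ to $P^\perp$, so $|L|\le|\varphi|$; also $|c|\le0.1|\varphi|$. The form $b=d_Aa$ satisfies the elliptic system $b^+=L\om$, $d_Ab=[F\wedge a]$, and so belongs to $W^{1,q}$. We have $\dot P=\varphi$ and $\dot\om=c\om+\sigma\om^-$. For a unit vector $X$ it follows that $\dot g(X,X)=c+\sum\sigma_{ij}\langle\imath_X\om_i,\imath_X\om_j^-\rangle$. The last matrix is orthogonal, whence $|\dot g|_{op}\le|c|+\sqrt3|\sigma|$. Finally $\|\sigma\|\le\|\varphi\|/0.77$ by (\ref{Eq_Stokes}).
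\end{proof}

For fixed $A$, elliptic estimates show that $\varphi\mapsto(a,\dot g)$ is also bounded on $L^t$ for $1<t<\infty$ and on $W^{1,t}$ for $4<t\le q$.

\begin{lem}\label{Lem_Smoothing}
Let $\ind(M)=0$, $A\in\cA_q$, $|\Th|<0.28$ and $|\nabla\Th|\le\Lambda/2$. Then $A$ is a limit in $\cA_q$ of smooth connections $A_n$ such that $|\nabla\Th_n|\le\Lambda$ and $\Th_n$ is supported in a prescribed neighbourhood of the support of $\Th$.
\end{lem}

\begin{proof}
Choose smooth $A_n'\to A$ and let $\Th_n$ be mollifications of $\Th$. On forms $a$ with $\sum a_i\wedge F'_{n,i}=0$ impose the equations $\Th(A_n'+a)=\Th_n$ and $L=L^t$, where $L$ is computed at $A'_n$. By the previous proof the linearisation at $a=0$ is invertible, uniformly in $n$. The inverse function theorem gives solutions with $a_n,da_n\to0$ in $W^{1,q}$. They are smooth because the system is elliptic. The gradient bound holds for large $n$, since the connections and metrics converge uniformly.
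\end{proof}

\section{Compactness}\label{Sec_Compactness}

Let $V(x,r)$ be the volume of the ball $B(x,r)$ and put
\begin{equation*}
\vv(A)=\inf\{r^{-4}V(x,r):\ x\in M,\ 0<r\le1\}.
\end{equation*}
This quantity is continuous under uniform convergence of metrics.

\subsection{Volumes of balls}

A bound on $\nabla\Th$ does not bound the Ricci curvature. Nevertheless Lemma~\ref{Lem_Ricci}(a) is a sufficient substitute. Let $H_t$ be the heat kernel. For a fixed time $t_0$ define the \emph{depth}
\begin{equation*}
\rho(x)=\log\int H_{t_0}(x,y)H_{t_0}(y,y)\,dy .
\end{equation*}

\begin{lem}\label{Lem_Heat}
For each $\Lambda$ there are $t_0$ and $C$ such that any smooth $A\in\cA_q$ with $|\nabla\Th|\le\Lambda$ has the following properties.

{\rm(a)} $V(x,2r)\le CV(x,r)$ and $r^4V(x,1)\le CV(x,r)$ for $r\le1$.

{\rm(b)} $|\rho+\log V(\cdot,1)|+|\nabla\rho|+|\Delta\rho|\le C$, and $\|\dot\rho\|\le C\|\dot g\|$ for every variation of the metric.
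\end{lem}

\begin{proof}
\textbf{Fisher information.} Put $u=H_t(x,\cdot)$, $f=\log u$, $I=\int|\nabla f|^2u$ and $K=\int|\nabla^2f|^2u$. Integration by parts gives $I^2\le4K$ and $\int|\nabla f|^4u\le16K$. By Lemma~\ref{Lem_Ricci}(a),
\begin{equation*}
\Bigl|\int\Ric(\nabla f,\nabla f)u\Bigr|\le C\int\bigl(|\nabla f||\nabla^2f|+|\nabla f|^3+|\nabla f|^2\bigr)u\le C\sqrt{IK}+CI .
\end{equation*}
Hence $I'=-2K-2\int\Ric(\nabla f,\nabla f)u\le-I^2/2+CI^{3/2}$ when $I$ is large. For small $t$ we conclude that
\begin{equation}\label{Eq_Fisher}
I\le\frac2t+\frac C{\sqrt t}\le\frac4t,\qquad \int|\nabla u|\le\frac2{\sqrt t},\qquad\int d(x,\cdot)\,u\le4\sqrt t .
\end{equation}

\textbf{Doubling.} We adapt an estimate of Hamilton \cite{Ham}. Let now $u$ be any solution of the heat equation with $\kappa\le u\le1$, where $\kappa=e^{-100}$, and put $e=|\nabla u|^2/u$. In Bochner's formula the term $\mathsf T*\nabla u*\nabla^2\log u$ is absorbed by $-2u|\nabla^2\log u|^2$. This leaves
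\begin{equation*}
(\partial_t-\Delta)(te+u\log u)\le t\dv X+Ct(e^{3/2}+e),\qquad|X|\le Ce .
\end{equation*}
Let $N$ be the supremum of $se(\cdot,s)$ for $s\le t$. Duhamel's formula and (\ref{Eq_Fisher}) give $te+u\log u\le C\sqrt t\,(N+N^{3/2})$. By continuity in $t$, starting from smooth initial data, we get $N\le1$ and $te\le u(1-\log u)$ for small $t$. Thus $\sqrt{1-\log u}$ has Lipschitz constant $1/(2\sqrt t)$. In particular
\begin{equation}\label{Eq_Lip}
|\nabla e^{t\Delta}\phi|\le Ct^{-1/2}\sup|\phi| .
\end{equation}
Take the initial value $\kappa+(1-\kappa)1_{B(x,r)}$ and $t=r^2/64$. Then $u(x)\ge1/2$ by (\ref{Eq_Fisher}), and so $u\ge2\kappa$ on $B(x,2r)$. Conservation of mass gives $\kappa V(x,2r)\le V(x,r)$ for small $r$. The range $r\le1$ follows by a covering argument.

\textbf{Gaussian bounds.} Let $\Omega\subset B(x,r)$ be a domain. As in \cite{Led}, the inequality dual to (\ref{Eq_Lip}) is $\|1_\Omega-e^{t\Delta}1_\Omega\|_{L^1}\le C\sqrt t\,|\partial\Omega|$. By (\ref{Eq_Lip}) again, $e^{t\Delta}1_\Omega(y)\le1/2$ as soon as $V(y,\sqrt t/C)>4|\Omega|$. Together with doubling this gives, for small $r$ and some $n$, the isoperimetric inequality $Cr|\partial\Omega|\ge|\Omega|^{1-1/n}V(x,r)^{1/n}$. Thus a local Sobolev inequality holds and Moser's iteration is available \cite{SC}. It applies also to $|\nabla u|^2$, which satisfies $(\partial_t-\Delta)|\nabla u|^2\le\dv(|\nabla u|^2X)+C|\nabla u|^2$ with bounded $X$. For $t\le t_0$ we obtain
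\begin{equation}\label{Eq_Gauss}
\bigl(H_t+\sqrt t\,|\nabla H_t|+t|\partial_tH_t|\bigr)(x,y)\le\frac{C\exp(-d(x,y)^2/Ct)}{V(x,\sqrt t)},\qquad H_t(x,x)\ge\frac1{CV(x,\sqrt t)} .
\end{equation}

The entropy $\mathcal N(t)=-\int H_t\log H_t$ differs from $\log V(x,\sqrt t)$ by a bounded amount. One inequality is contained in (\ref{Eq_Gauss}). The other follows from (\ref{Eq_Fisher}) and Jensen's inequality for the weight $\exp(-Cd(x,\cdot)/\sqrt t)$. Since $\mathcal N'=I\le2/t+C/\sqrt t$, the second inequality of (a) follows.

\textbf{The depth.} By doubling, $V(\cdot,1)$ varies at most exponentially. So (\ref{Eq_Gauss}) gives the pointwise bounds in (b). Writing $u_s=H_s(x,\cdot)$ and $u'_s=H_s(y,\cdot)$ we have
\begin{equation*}
\dot H_t(x,y)=\int_0^t\!\!\int(\dot g-\tfrac12\tr\dot g\cdot g)(\nabla u_s,\nabla u'_{t-s})\,ds-\frac12\,\partial_t\int_0^t\!\!\int\tr\dot g\;u_su'_{t-s}\,ds .
\end{equation*}
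Split the integrals at $s=t/2$ and let $\partial_t$ fall on the factor whose time is at least $t/2$. That factor is estimated pointwise by (\ref{Eq_Gauss}). The other one, at time $s$, has integral at most $Cs^{-1/2}$ in either variable, even with an exponential weight. Hence $|\dot\rho(x)|\le\int k(x,z)|\dot g(z)|\,dz$, where $k$ has bounded integrals in each variable. Schur's test completes the proof.
\end{proof}

\begin{rem}\label{Rem_Open}
By parabolic Schauder theory $\rho$, $\nabla\rho$, $\Delta\rho$ and the operator $\dot g\mapsto\dot\rho$ depend continuously on $g\in C^\alpha$, in the uniform and operator norms. Hence (b) holds, with $2C$ in place of $C$, for all metrics sufficiently $C^\alpha$--close to that of a connection as in Lemma~\ref{Lem_Smoothing}.
\end{rem}

\subsection{Bubbles}

By the harmonic radius at $x$ we mean the largest scale on which there is an orbifold local diffeomorphism from a Euclidean ball to $M$, centred at $x$, whose coordinates are harmonic and in which the metric is $W^{1,q}$--close to the flat one. The following lemma is related to Biquard's obstruction to desingularisation \cite{Biq}.

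\begin{lem}\label{Lem_Bubbles}
Let $A_i\in\cA_q$ with $\|\nabla\Th_i\|_{L^q}\le C$. Suppose that $V(x,r)\ge r^4/C$ for $r\le1$ and all $x$ in the unit neighbourhood of a set $U_i\subset M$. Then the harmonic radius is bounded below on $U_i$. If $U_i=M$, then modulo diffeomorphisms and gauge transformations a subsequence of $(g_i,A_i,F_i)$ converges weakly in $W^{1,q}$, with limit in $\cA_q$.
\end{lem}

\begin{proof}
Otherwise choose points as in \cite{A1} and rescale by their harmonic radii $r_i\to0$. After rescaling $\nabla\Th_i,T_i\to0$ in $L^q$ and $|F_i|\le Cr_i^2$. By Lemma~\ref{Lem_Ricci}(a) and the Ricci equation in harmonic coordinates, a subsequence converges strongly in $W^{1,q}_{loc}$. The limit is a complete non--flat orbifold with Euclidean volume growth on which $\Lambda^+$ is flat and $P$ is parallel. By volume comparison its universal orbifold cover $X$ is a finite cover. It is hyperK\"ahler, so its singular points are isolated. They are finite in number, since they lie over zero--dimensional strata and $M$ has only finitely many of these.

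By \cite{CN} the tangent cones of $X$ at infinity are flat and the convergence to them is smooth away from the vertex. Thus $X$ has finite topology, and $\int|\Rm|^2<\infty$ by the Gauss--Bonnet formula. Hence $X$ is ALE of order four \cite{BKN,Bando}.

The regular part of $X$ retracts onto a simply connected compact domain. On this domain the pull--back of $A_i$ has curvature $O(r_i^2)$, so $A_i=O(r_i^2)$ in $W^{1,q}$ in a suitable gauge \cite{U2}. A weak limit $a$ of $r_i^{-2}A_i$ satisfies $da=P\om$. Therefore all K\"ahler forms of $X$ are exact.

Let $R$ be the radius on the end and solve $\Delta u=4$ with $u=R^2/2+O(R^{-1})$. Let $\beta$ be the primitive part of $i\partial\bar\partial u$ for one of the complex structures. It is anti--self--dual, exact and $O(R^{-3})$. It has a primitive which is $O(R^{-2})$, since the link is a rational homology sphere. Hence $\int|\beta|^2=-\int\beta\wedge\beta=0$. As this holds for all three complex structures, $\nabla^2u=g$. Thus $X$ is a Ricci--flat four--dimensional cone and is flat, a contradiction.

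The last assertion follows from the Cheeger--Gromov and Uhlenbeck compactness theorems, because $|\nabla F|\le C|\nabla\Th|$.
\end{proof}

\subsection{Collapse}

\begin{prop}\label{Prop_Collapse}
Given $M$, $\Lambda$ and $v_1>0$, there is $v_2>0$ with the following property. If $A\in\cA_q$ is smooth, $|\nabla\Th|\le\Lambda$, and $\Th(x)=0$ whenever $V(x,1)\le v_1$, then $\vv(A)\ge v_2$.
\end{prop}

\begin{proof}
By Lemma~\ref{Lem_Heat}(a) it is enough to bound $V(x,1)$ from below. Suppose that its minimum tends to zero along a sequence of metrics $g_i$. The set $\{V(\cdot,1)\ge v_1\}$ is covered by boundedly many unit balls. By Lemmas \ref{Lem_Heat} and \ref{Lem_Bubbles} the harmonic radius is bounded below on any fixed neighbourhood of it. We mollify $g_i$ there and forget the connections. So we may assume that $g_i$ is anti--self--dual with $\Ric=-3g_i$ outside a set $K_i$, which is a union of boundedly many balls of bounded radius and bounded geometry. From now on $\nabla$, $A$ and $F$ refer to the Levi--Civita connection. By the Gauss--Bonnet formula the energy $\int|\Rm|^2$ is bounded.

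By a \emph{limit} we mean a pointed measured Gromov--Hausdorff limit $(Y,\nu)$ of a subsequence of $(M,g_i,x_i,\vol/V(x_i,1))$, where $V(x_i,1)\to0$. Then $d(x_i,K_i)\to\infty$, so $Y$ is a non--compact $RCD(-3,4)$ space \cite{GKMS}. If it contains an open subset which is an interval, then it is a line or a half--line, and $\nu$ has a positive continuous density in the interior \cite{KL}. In this case we call $Y$ one--dimensional. A point of $Y$ is \emph{regular} if the curvature of $g_i$ is bounded on the corresponding balls of some fixed radius.

\medskip
\textbf{The first step: regular points.} We follow Cheeger and Tian \cite{CT}, with integrality in place of $F$--structures. We claim that a ball $B(x,r)$ disjoint from $K_i$, with $r\le1$ and energy less than some $\eps_0(M)$, satisfies
\begin{equation}\label{Eq_CT}
\int_{B(x,r/2)}|\Rm|^2\le Cr^{-4}V,\qquad V=V(x,r).
\end{equation}
Let $\mathcal E(t)$ be the energy of $B(x,t)$. For $l\ll r$ let $s(y)$ be the largest $s\le l$ such that $|\Rm|\le s^{-2}$ on $B(y,s)$. Recall that if $s^4$ times the \emph{mean value} of $|\Rm|^2$ on an Einstein ball of radius $s\le1$ is small, then $s^2|\Rm|$ is small on half of the ball \cite{A2}. By a covering argument, the set $\{s<\lambda\}$ has volume at most $C\lambda^4\mathcal E(t+Cl)$ in $B(x,t+2l)$ for $\lambda<l$. Hence the integral of $s^{-3}$ over that ball is at most $Vl^{-3}+CV^{1/4}\mathcal E(t+Cl)^{3/4}$.

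The chopping theorem \cite{CG} encloses any set in a manifold of bounded curvature in a domain contained in its $\frac1{10}$--neighbourhood. The boundary has bounded second fundamental form, its area is bounded by a multiple of the volume of the collar, and the domain is invariant under isometries preserving the set. Apply it to the preimage of $B(x,t')$ in the frame bundle of a smoothing of $s^{-2}g$; this bundle is a manifold. Averaging over $t'\in[t,t+l]$, we find a domain $\Omega\supset B(x,t)$ for which the boundary term $\beta$ in the formula $8\pi^2\chi(\Omega)=\int_\Omega|\Rm|^2+\beta$ satisfies $|\beta|\le Cl^{-1}\int s^{-3}$. The orbifold Euler characteristic has denominator bounded in terms of $M$. So either $|\beta|\ge\eps_0$ or $\chi(\Omega)=0$. In both cases
\begin{equation*}
\mathcal E(t)\le|\beta|\le\tfrac1{32}\mathcal E(t+Cl)+CVl^{-4}.
\end{equation*}
Iteration with $l$ halved at each stage gives (\ref{Eq_CT}).

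Consequently, away from finitely many points of a limit $Y$, the measures $|\Rm|^2\vol/V(x_i,1)$ subconverge to a locally finite measure $\mathfrak e$. A point there is regular if $r^4\mathfrak e(B_r)/\nu(B_r)\to0$. This holds $\nu$--almost everywhere. If $Y$ is one--dimensional, it holds at every interior point where the energy does not concentrate.

Near a regular point we use the theory of collapse with bounded curvature \cite{F1,F2,CFG}, which applies to orbifolds through their frame bundles. The pull--backs of $g_i$ by the exponential maps converge smoothly to an anti--self--dual Einstein ball $X$, and locally $Y=X/G$. Here $G$ is a closed pseudogroup of isometries with nilpotent Lie algebra $\mathfrak n$. Principal orbits have finite isotropy, and on them $\nu$ has a positive continuous density. In the same way the $SO(3)$--bundles $Q_i$ of frames of $\Lambda^+$ converge equivariantly to $Q_X/G$. We give $Q_i$ the connection metric for which the twistor fibres are unit spheres.

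\medskip
\textbf{The second step: counting sections.} Fix $j\ge10$. A \emph{test section} is a section $u\ne0$ of $S^{2j}_+$, supported outside $K_i$, with $\|\nabla u\|^2\le3j\|u\|^2$. We claim that the number of test sections with disjoint supports is bounded independently of $i$.

Let $J_a$ be the generators of $\mathfrak{so}(3)$ on $S^k_+$, so that $\sum J_a^2=-k(k+2)/4$. The operator $\sum I_a\otimes J_a$ has norm $(k+2)/2$. For a section $u$ of $S^k_+$ or $S_-\otimes S_+^k$, integration by parts turns $\sum\int\langle I_a\nabla u,J_a\nabla u\rangle$ into a curvature term. Outside $K_i$ its integrand is $\pm\frac12k(k+2)|u|^2$. Hence
\begin{equation}\label{Eq_Landau}
\|\nabla u\|^2\ge k\|u\|^2-C_k\int_{K_i}|u|^2 .
\end{equation}
Outside $K_i$ the Lichnerowicz formula reads $\cD_j\cD_j^*=\nabla^*\nabla-3$, while $\cD_j^*\cD_j=\nabla^*\nabla-2j-2$ on the summand $S_+^{2j}$. By (\ref{Eq_Landau}) with $k=2j-1$, the inequality $\|\cD_j^*u\|^2\le j\|u\|^2$ implies $\|u\|_{W^{1,2}}\le C\|u\|_{L^2(K_i)}$. By Rellich's lemma on $K_i$, the operator $\cD_j\cD_j^*$ has boundedly many eigenvalues in $[0,j]$. Since $\ind\cD_j$ does not depend on $i$, the same is true of $\cD_j^*\cD_j$. The claim follows.

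Next, \emph{a limit which is not one--dimensional produces test sections.} Choose a regular point, represented by $x\in X$ on a principal orbit. Then $\dim\mathfrak n\le2$. Each $K\in\mathfrak n$ has a momentum section $\mu_K$ of $\Lambda^+$, a multiple of $(\nabla K)^+$. We can choose a unit vector $z\in\Lambda^+_x$ orthogonal to all $\mu_K(x)$.

The curvature of the circle bundle $Q_X\to Z$ over the twistor space is a symplectic form compatible with the metric. Let $J$ be its almost complex structure. The Hamiltonians of $\mathfrak n$ vanish at $z$, so the orbit of $z$ is isotropic and $T_zZ=\mathfrak nz\oplus J\mathfrak nz\oplus W$ orthogonally. Let $j$ be divisible by the order of the stabiliser of $z$. On the slice with coordinates $(y,w)\in J\mathfrak nz\oplus W$ take the function $\exp(-j|y|^2/2-j|w|^2/4)$, cut off at a fixed small radius. Using the radial gauge, extend it to a $G$--invariant function $\phi$ on $Q_X$ of weight $j$ under the circle. After rescaling lengths by $\sqrt j$ and letting $j\to\infty$, this becomes a ground state of the constant unit magnetic field on $\mathbb C^3$. Each complex direction contributes $1$ to its energy. So the Rayleigh quotient of $\phi$ on $Q_X/G$ is $j^2+3j+o(j)$, where $j^2$ comes from the circle. Fix $j\ge10$ for which it is less than $j^2+4j$.

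A Lipschitz function can be transplanted to nearby spaces with an arbitrarily small increase of its Rayleigh quotient \cite{CC}, and then projected to weight $j$. Thus every pointed $Q_i$ sufficiently close to this limit carries a function of weight $j$, supported at bounded distance from the base point, with quotient less than $j^2+4j$. Its isotypic components are sections of $S_+^{2j'}$ with $j'\ge j$, and the vertical part of their quotient is $j'(j'+1)$. By (\ref{Eq_Landau}) the components with $j'>j$ have quotient greater than $j^2+5j$. Therefore the component with $j'=j$ is a test section.

\medskip
\textbf{The third step: one--dimensional models.} At a regular interior point of a one--dimensional limit, $\mathfrak n$ is abelian or Heisenberg and acts simply transitively on the levels of a distance function $t$ on $X$. Choose an invariant frame of $\Lambda^+$ parallel along $\partial_t$, and write $\om_1=dt\wedge e_1+e_2\wedge e_3$ etc., and $A_i=\sum a_{ij}e_j$. The equation $d_A\om=0$ on a level says that $a$ is symmetric. On a given level we may assume $de_1=c\,e_2\wedge e_3$ and $de_2=de_3=0$. The tangential part of $F=\om$ is then
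\begin{equation*}
c\,a_{i1}\delta_{1j}+(\mathrm{cof}\,a)_{ij}=\delta_{ij}.
\end{equation*}
It follows that $a=\mathrm{diag}(u,u^{-1},u^{-1})$ with $u^2-1=cu^3$. The Chern--Simons form of a level is therefore
\begin{equation}\label{Eq_CS}
\mathrm{cs}=\sum A_i\wedge F_i-A_1\wedge A_2\wedge A_3=(u+u^{-1})\,e_1\wedge e_2\wedge e_3 .
\end{equation}

The remaining part of $F=\om$ is $\partial_tA_i=e_i$. So $A_1=\alpha_1\sigma_1$, $A_2=\alpha\sigma_2$, $A_3=\alpha\sigma_3$ for a fixed invariant coframe, with $\alpha_1'/\alpha_1=1/u$ and $\alpha'/\alpha=u$. Moreover $u^2-1$ is a constant multiple of $\alpha_1/\alpha^2$. Hence
\begin{equation*}
u'=(u^2-1)(1-2u^2)/2u^2 .
\end{equation*}
A solution exists for all $t$ only if $1/\sqrt2\le|u|\le1$. (The extreme values are the complex and real hyperbolic cusps.) The principal curvatures of the levels are $(1-u')/u$ and $u+u'/u$. For a complete model they all lie in $[\frac12,2]$ or all lie in $[-2,-\frac12]$, and the curvature tensor is bounded by an absolute constant.

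\medskip
\textbf{The fourth step: the deepest point.} Let $o_i$ minimise $V(\cdot,1)$ and let $(Y,\nu)$ be a limit based at $o_i$. Then
\begin{equation}\label{Eq_Min}
\nu(B(y,1))\ge1\quad\text{for all }y\in Y .
\end{equation}
We show that $Y$ is one--dimensional. Let $c(t)$ be a ray from the base point. Any limit of $(Y,c(t_n))$ with $t_n\to\infty$ is a limit in our sense, contains a line and has no concentration of energy. It is one--dimensional. Otherwise the second step would give test sections, with the same $j$, near arbitrarily many of the points $c(t_n)$ in the same $(M,g_i)$. So it is a complete model.

Fix $T$ large and $T'>T$. For large $i$ let $f_i$ be the mollification of $d(o_i,\cdot)$ at a small fixed scale, near a geodesic approximating $c[T,T']$. On local covers the metric and $f_i$ are $C^2$--close to a complete model and its function $t$. Thus the levels of $f_i$ there are compact, connected and of intrinsic diameter less than $1$. Their principal curvatures have a common sign and absolute value at least $1/4$. The sign is positive, since otherwise $\nu(B(c(t),1))$ would decay exponentially, contrary to (\ref{Eq_Min}). So the flow of $-\nabla f_i/|\nabla f_i|^2$ contracts the levels exponentially, and those between $T$ and $T+1$ have diameter at most $Ce^{-(T'-T)/5}$. Letting $i\to\infty$ and then $T'\to\infty$, we find an open interval in $Y$.

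\medskip
\textbf{The fifth step: the Chern--Simons invariant.} Write $\nu=f(t)\,dt$. At the regular points, that is, outside a finite set, put $\Phi=\frac16(u+u^{-1})f$. Then $|\Phi|\ge f/3$.

Near a regular point the limit of $Q_i$ is the product of an interval with $SO(3)/H$, where $H$ is finite. Embed $SO(3)/H$ in a representation. Averaging, mollifying and projecting a Gromov--Hausdorff approximation gives an equivariant map from $Q_i$ to $SO(3)/H$ over a collar. This is a flat connection with structure group $H$. On local covers its parallel frames converge smoothly to an invariant frame. The Chern--Simons form of $A$ relative to this flat connection therefore converges on the levels to (\ref{Eq_CS}).

Let $\chi$ be a compactly supported function on $Y$ which changes between $0$ and $1$ in one or two such collars, and let $\chi_i$ be its mollified lifts. Then
\begin{equation}\label{Eq_Pont}
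\frac1{4\pi^2}\int\Bigl(\chi_i\sum F_a\wedge F_a+d\chi_i\wedge\mathrm{cs}\Bigr)
\end{equation}
is a relative Pontryagin number. It is rational with bounded denominator. Indeed, $|H|\,p_1$ lifts to $H^4(BSO(3),BH;\Z)$. Moreover, by the Leray spectral sequence a fixed multiple of any integral orbifold class descends to the underlying space, since the orders of the local groups annihilate their higher cohomology. But (\ref{Eq_Pont}) is $O(V(o_i,1))$, so it vanishes for large $i$. Dividing by $V(o_i,1)$ we obtain $\int(\chi f+\chi'\Phi)\,dt=0$.

Thus $\Phi$ extends to a primitive of $f$ on all of $Y$, which vanishes at the end point if $Y$ is a half--line. Since $0<\Phi'\le3|\Phi|$ almost everywhere, Gronwall's lemma shows that $\Phi$ has no zero. So $Y$ is a line and $\Phi$ has constant sign. Then one of the two ends has finite measure, which contradicts (\ref{Eq_Min}).
\end{proof}

\section{Existence}\label{Sec_Existence}

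Suppose that $\ind(M)=0$ and that $A_0$ is a smooth negative definite connection with $|\Th_0|<\eta$ for some $\eta<0.27$. Let $r>0$ be so small that $|\Th_0|^2+r^2|\nabla\Th_0|^2<\eta^2$. Put $\Lambda=1/r$, let $\rho$ be the depth of Lemma~\ref{Lem_Heat}, and let $\rho_0$ be its maximum for $A_0$. Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For small $\eps,\delta>0$ and $p\ge8$ define
\begin{equation*}
w=\delta+(1-\delta)\chi\bigl(\eps(\rho-\rho_0)\bigr),\qquad
B=\delta+\frac{|\Th|^2}{w^2}+r^2|\nabla\Th|^2,\qquad J_p(A)=\int B^{p/2}\vol .
\end{equation*}
The parameters will be chosen in the order $r,\eps,\delta,p$. For small $\delta$ we have $B\le\eta^2$ at $A_0$.

\subsection{Minimisers}

Choose $v_1$ so that, in Lemma~\ref{Lem_Heat}, $V(x,1)\le v_1$ implies $\rho(x)\ge\rho_0+\eps^{-1}+1$. Let $v_2\le\vv(A_0)$ be given by Proposition~\ref{Prop_Collapse}. By Lemma~\ref{Lem_Bubbles} and lower semicontinuity, $J_p$ attains its minimum on $\{A\in\cA_p:\ \vv(A)\ge v_2/2\}$ at some $A_{\delta,p}$.

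Apply Lemma~\ref{Lem_Bubbles} twice more, with $q=8$. Along a sequence $p\to\infty$ the minimisers converge to a connection $A_\delta$ with $B\le\eta^2$. Along a sequence $\delta\to0$ these converge to a connection $A_*$ with $|\Th|\le\eta$ and $|\nabla\Th|\le\Lambda/2$, for which $\Th=0$ where $\rho\ge\rho_0+\eps^{-1}$. Lemma~\ref{Lem_Smoothing} and Proposition~\ref{Prop_Collapse} give $\vv(A_*)\ge v_2$. We may therefore fix $\delta$ with $\vv(A_\delta)>v_2/2$.

For large $p$ in our sequence, $A_{\delta,p}$ then satisfies $\vv>v_2/2$ and $|\Th|<0.27$. So \emph{it is an unconstrained critical point of $J_p$}. By Remark~\ref{Rem_Open} it also satisfies
\begin{equation}\label{Eq_Weight}
|\nabla w|+|\Delta w|\le C_r\eps,\qquad\|\dot w\|\le C_r\eps\|\dot g\|,
\end{equation}
where $C_r$ depends only on $r$. Put $m=B^{p/2-1}$. For the variations of Lemma~\ref{Lem_Linear} the equation $\dot J_p=0$ reads
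\begin{multline}\label{Eq_EL}
\int m\bigl(w^{-2}\langle\Th,\varphi\rangle+r^2\langle\nabla\Th,\nabla\varphi\rangle\bigr)\\
=\int m\Bigl(\frac{r^2}2\,\dot g(\nabla\Th,\nabla\Th)-r^2\langle\nabla\Th,[a,\Th]\rangle+\frac{|\Th|^2}{w^3}\,\dot w-\frac B{2p}\tr\dot g\Bigr).
\end{multline}

Let us check that the minimiser is smooth. Locally (\ref{Eq_EL}) has the form $\dv(m\nabla\Th)=\dv X$. This is a non--degenerate system of $p$--Laplace type with H\"older coefficients. For such systems $X\in L^t$ with $t\ge p/(p-1)$ implies $|\nabla\Th|^{p-1}\in L^t$, and if $X$ is H\"older continuous then so is $\nabla\Th$; see \cite{U1,DM,AM}. Suppose that $B^{p/2}\in L^s$, as is true for $s=1$. By the mapping properties of $\varphi\mapsto(a,\dot g,\dot w)$ and Sobolev's embedding we may take $X\in L^t$ whenever $1/t>1/s-1/4$. So $s$ can be multiplied by any number less than $\frac43\cdot\frac{p-1}p$. After finitely many steps $s>4$, and $\nabla\Th$ is H\"older continuous. Schauder estimates, applied in turn to $g$ in harmonic coordinates, to $A$ in Coulomb gauge and to $\Th$, now give smoothness.

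\subsection{The main estimate}

Write $\gamma=|\nabla\Th|$ and $\Psi=mw^{-2}\Th+r^2\nabla^*(m\nabla\Th)$. We estimate $\|\Psi\|$ in two ways.

\textbf{The upper bound.} Take $\varphi=\Psi$ in (\ref{Eq_EL}). Lemma~\ref{Lem_Linear} and (\ref{Eq_Weight}) give
\begin{equation}\label{Eq_Upper}
\|\Psi\|\le1.2\,\|mr^2\gamma^2\|+Cr\|mr\gamma\|+C_r\eps\bigl\|m\sqrt B\,w^{-2}\Th\bigr\|+Cp^{-1}\|mB\| .
\end{equation}

\textbf{The lower bound.} The computation is of the kind used in \cite{CM}. The mixed term of $\|\Psi\|^2$ equals
\begin{equation*}
r^2\int\Bigl(2m^2w^{-2}\gamma^2+m\bigl\langle\nabla(mw^{-2}),\nabla|\Th|^2\bigr\rangle\Bigr).
\end{equation*}
For $X=m\nabla\Th$ we have $\|\nabla^*X\|^2=\int\bigl(\sum\langle\nabla_iX_j,\nabla_jX_i\rangle+\Ric(X,X)+F*X*X\bigr)$. Expand the sum and drop the term $|\nabla_{\nabla m}\Th|^2$. Commuting derivatives produces a term $\nabla(m^2)*F*\Th*\nabla\Th$, which we integrate by parts using $|\nabla F|\le C\gamma$. The result is
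\begin{equation*}
\|\nabla^*X\|^2\ge\int m\langle\nabla m,\nabla\gamma^2\rangle+\int m^2\bigl(|\nabla^2\Th|^2+\Ric(\nabla\Th,\nabla\Th)-C\gamma^2-C|\Th|^2\bigr).
\end{equation*}
The terms of $\|\Psi\|^2$ containing $\nabla m$ add up to $r^2\int m\langle\nabla m,\nabla B-|\Th|^2\nabla w^{-2}\rangle$. Integrate the second summand by parts. By (\ref{Eq_Weight}), all terms containing derivatives of $w$ are then bounded by $C_r\eps\int m^2(w^{-4}|\Th|^2+r^2w^{-2}\gamma^2)$. With $\kappa=Cr^2+C_r\eps$, Lemma~\ref{Lem_Ricci}(b) gives
\begin{equation}\label{Eq_Lower}
\|\Psi\|^2\ge r^2\!\int m\langle\nabla m,\nabla B\rangle+\int m^2\Bigl((1-\kappa)\frac{|\Th|^2}{w^4}+(2-\kappa)\frac{r^2\gamma^2}{w^2}-(21+72|\Th|)r^4\gamma^4\Bigr).
\end{equation}

\textbf{Comparison.} Squaring (\ref{Eq_Upper}) gives the term $1.5\int m^2r^4\gamma^4$ and terms with small coefficients. At a point where $B\le0.27^2$ put $x=|\Th|$. Since $w\le1$,
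\begin{equation*}
(22.5+72x)\,r^2\gamma^2\le(22.5+72x)(0.27^2-x^2)\le1.641+5.25x-22.5x^2<1.95 .
\end{equation*}
This is the origin of the number $0.27$. We choose $r$, and then $\eps$, so that the margin $2-1.95$ absorbs the small terms. Then (\ref{Eq_Upper}) and (\ref{Eq_Lower}) imply
\begin{equation}\label{Eq_Final}
r^2\int m\langle\nabla m,\nabla B\rangle+\int m^2\Bigl(\frac{B-\delta}{50}-\frac{CB}{p^2}\Bigr)\le C\int_{\{B>0.27^2\}}m^2B^2,
\end{equation}
with $C$ independent of $p$.

Let $b=J_p(A_{\delta,p})^{2/p}$, so that $\limsup b\le\eta^2$. Suppose that $b\ge\delta'>\delta$ for infinitely many $p$, and put $f=(B/b)^{(p-1)/2}$. Since $\int f^{p/(p-1)}=1$, we have $\|f\|_{L^1}\le C$ and $\|f\|\ge1/C$. Further, $m^2B=b^{p-1}f^2$ and $m\langle\nabla m,\nabla B\rangle\ge b^{p-1}|\nabla f|^2/p$. On the set $\{2B\le\delta+\delta'\}$ the function $f$ tends to zero uniformly. On the set $\{B>0.27^2\}$ we have $B\le C\theta^pf^{1/4}$ for some $\theta<1$, because $\eta<0.27$. Therefore (\ref{Eq_Final}) gives
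\begin{equation*}
\|f\|^2_{W^{1,2}}\le Cp\,\theta^p\int f^{9/4}\le Cp\,\theta^p\|f\|_{L^4}^{5/3}\|f\|_{L^1}^{7/12}\le Cp\,\theta^p\|f\|_{W^{1,2}}^{5/3}.
\end{equation*}
The Sobolev constant is uniform here, since the metrics converge. It follows that $\|f\|\to0$, a contradiction.

Thus $b\to\delta$. Hence $B\le\delta$ for the limit $A_\delta$, which means that $\Th=0$. By Lemma~\ref{Lem_Ricci}(a) its metric is anti--self--dual Einstein, and it is smooth in harmonic coordinates. We have proved the following.

\begin{thm}\label{Thm_Existence}
Let $M$ be a compact oriented four--orbifold with $\ind(M)=0$. If $M$ carries a negative definite connection with $|\Th|<0.27$ everywhere, then it carries an anti--self--dual Einstein metric of negative scalar curvature.\qed
\end{thm}

\section{Examples}\label{Sec_Examples}

\subsection{Hyperbolic orbifolds}

We start from polytopes of the kind introduced by Makarov, see \cite{Vin}. Consider five hyperplanes $\mathsf F_1,\dots,\mathsf F_5$ in hyperbolic four--space whose Coxeter diagram is linear with labels $3,5,3,5$. Any three nodes span a spherical diagram. Removing the first or the last node leaves the diagram of a compact hyperbolic tetrahedron, and removing any other node leaves a spherical one. So the vertices opposite to $\mathsf F_1$ and $\mathsf F_5$ are hyperideal. Truncating them by their polar hyperplanes $\Pi_1$ and $\Pi_5$ gives a compact Coxeter polytope $\Delta$, whose two new facets are orthogonal to their neighbours.

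Call the double of $\Delta$ along $\Pi_1$ a \emph{block}. Let $\Delta_n$ be the Coxeter polytope formed by $n$ consecutive blocks, glued by reflection along facets of type $\Pi_5$. Let $O_n$ be the oriented hyperbolic orbifold obtained by doubling $\Delta_n$ along its whole boundary.

\begin{lem}\label{Lem_Index}
$\ind(O_n)=0$.
\end{lem}

\begin{proof}
In the representation ring of $Spin(4)$ we have $S^3_+-S^3_-=(S_+-S_-)(\Lambda^1+\Lambda^2)$. So the sum of the indices for the two orientations is the Euler characteristic of $O_n$ with coefficients in the flat bundle $\mathfrak{so}(4,1)\cong\Lambda^1\oplus\Lambda^2$. The two indices agree, since $O_n$ has a reflection.

The invariants of the local groups in $\mathfrak{so}(4,1)$ have dimensions $10,10,4,1,0$ on the cells of dimensions $4,3,2,1,0$. So the Euler characteristic is $20-10f_3+4f_2-f_1$, where $f_k$ is the number of $k$--faces of the polytope. For $\Delta$ we have $(f_3,f_2,f_1)=(7,18,22)$, which gives zero. Gluing two polytopes along a truncation facet subtracts $(6,14,16)$ from the sum of these triples, so the expression is additive.
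\end{proof}

Let $v$ be the vertex of $\Delta$ opposite to $\mathsf F_3$. In the ball model centred at $v$ choose complex coordinates $(z_1,z_2)$ compatible with the orientation, such that the local group of $O_n$ is generated by complex conjugation and by the rotations $\Z_3\times\Z_5$ of the two coordinates. Put
\begin{equation*}
x_j=\frac{|z_j|^2}{1-|z|^2},\qquad x=x_1+x_2,\qquad\alpha=\Bigl(\frac13,\frac35\Bigr),\qquad\xi=\alpha_1x_1+\alpha_2x_2 .
\end{equation*}

\begin{lem}\label{Lem_Room}
The domain $\{\xi\le0.055\}$ meets no facet hyperplane of the block other than those through $v$. Hence its quotient by the local group embeds in the double of the block.
\end{lem}

\begin{proof}
On the hyperboloid $X_0=1+2x$ and $|X_j|^2=4x_j(1+x)$. The hyperplane $\mathsf F_3$ has the equation $\langle a_1,X_1\rangle+\langle a_2,X_2\rangle=a_0X_0$, where
\begin{equation*}
|a_1|^2=\frac{\cos^2(\pi/5)}{\sin^2(\pi/3)}<0.873,\qquad|a_2|^2=\frac{\cos^2(\pi/3)}{\sin^2(\pi/5)}<0.724,
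\end{equation*}
and $a_0^2=|a_1|^2+|a_2|^2-1>0.596$. On our domain $9.06x_1+13.9x_2\le1+3x$. By the Cauchy--Schwarz inequality
\begin{equation*}
\bigl(|a_1||X_1|+|a_2||X_2|\bigr)^2\le4\Bigl(\frac{0.873}{9.06}+\frac{0.724}{13.9}\Bigr)(1+x)(1+3x)<0.594\,X_0^2 .
\end{equation*}
So the domain misses $\mathsf F_3$. Also $X_0\le1.33$ on it, so that the distance $d$ from $v$ satisfies $\sinh^2d<1$. Inverting the Gram matrix one finds $\sinh^2d=3.86\ldots$ for $\Pi_5$, and $\sinh^2d=2.72\ldots$ for the mirror image of $\mathsf F_1$ in $\Pi_1$. The mirror image of $\Pi_5$ is farther than $\Pi_5$.
\end{proof}

\subsection{Weighted blow--up}

The toric orbifold $\mathbb C^2/(\Z_3\times\Z_5)$ is given by the vectors $(1,0)$ and $(0,1)$ in the lattice $\frac13\Z\oplus\frac15\Z$. Adding the primitive vector $\alpha$ to the fan defines a weighted blow--up $\hat U$, with exceptional curve $\Sigma$. Complex conjugation lifts to $\hat U$. Let $M_{n,k}$, $1\le k\le n$, be the orbifold obtained from $O_n$ by performing this blow--up, modulo conjugation, at the vertex $v$ in each of the first $k$ blocks.

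Since $\alpha_1+\alpha_2=14/15<1$, the first Chern class is negative on $\Sigma$. This is the condition under which Calderbank and Singer \cite{CS} found complete toric metrics on resolutions, and it suggested our choice.

\begin{lem}\label{Lem_IndexBlowup}
$\ind(M_{n,k})=0$.
\end{lem}

\begin{proof}
By excision, the effect of one blow--up may be computed on a compact toric K\"ahler orbifold divided by conjugation. On a K\"ahler surface $S^3_+=K^{3/2}\oplus K^{1/2}\oplus K^{-1/2}\oplus K^{-3/2}$, and conjugation interchanges the positive and negative powers. So the index on the quotient is $\chi(\mathcal O)+\chi(K^{-1})$.

The first summand is $1$. Near the blown--up point use the coordinates $\zeta_1=z_1^3$, $\zeta_2=z_2^5$ of the underlying variety and the section $z_1z_2\,\partial_1\wedge\partial_2$ of $K^{-1}$. The sheaf of sections of $K^{-1}$ is then $\mathcal O$ before the blow--up and $\mathcal O(\Sigma)$ after it. The direct image of the latter is $\mathcal O$. Its first higher direct image is spanned by the monomials $\zeta_1^a\zeta_2^b$ with $a,b<0$ and $a+3b\ge-1$, and there are none. So the index does not change, and Lemma~\ref{Lem_Index} applies.
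\end{proof}

\subsection{The connection}

We use a toric form of Przanowski's ansatz \cite{Prz}. Put $w_j=\log z_j$ and $t_j=\log|z_j|^2$. Let $u(t_1,t_2)$ be a strictly convex function with gradient $(x_1,x_2)$ and Hessian $H$. With $U=u+(t_1+t_2)/2$ define
\begin{equation}\label{Eq_Ansatz}
A_1=-i(\partial U-\bar\partial U),\qquad A_2+iA_3=2e^U\vartheta,\qquad\vartheta=dw_2-dw_1 .
\end{equation}
Then
\begin{equation*}
F_1=2i\bigl(\partial\bar\partial u+e^{2U}\vartheta\wedge\bar\vartheta\bigr),\qquad F_2+iF_3=4(1+x)\,e^Udw_1\wedge dw_2 .
\end{equation*}
The first form is a positive $(1,1)$--form and the second has type $(2,0)$. So $A$ is negative definite, and $F_i\wedge F_j$ is proportional to $\mathrm{diag}(\lambda,1,1)$, where
\begin{equation}\label{Eq_lambda}
\lambda=\frac{e^{-2U}\det H+\sum_{i,j}H_{ij}}{(1+x)^2},\qquad|\Th|=\sqrt6\,\frac{|1-\sqrt\lambda|}{2+\sqrt\lambda}.
\end{equation}
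For $u=-\log(1-|z|^2)$ we recover the functions $x_j$ used above, and $A$ is the Levi--Civita connection of the hyperbolic metric. The Legendre transform of this function is
\begin{equation*}
G_0=x_1\log x_1+x_2\log x_2-(1+x)\log(1+x).
\end{equation*}

We replace $G_0$ by $G_0+h(\xi)$ on the polygon $\{x_1,x_2\ge0,\ \xi\ge1/30\}$. To define $h$, put $y_0(\xi)=1.9\bigl(1-(30\xi)^{-3/2}\bigr)$. Since $y_0(0.055)>1.003$, there is a smooth function $y\le y_0$ with $0\le y'\le y_0'$, equal to $y_0$ where $y_0\le0.99$ and to $1$ near and beyond $\xi=0.055$. It satisfies
\begin{equation}\label{Eq_y}
0\le\xi y'\le\tfrac32(1.9-y).
\end{equation}
Let $h$ vanish near and beyond $0.055$ and satisfy $(\frac{14}{15}+2\xi)h''=y'/y$. Then $\log y=(\frac{14}{15}+2\xi)h'-2h$, and the Legendre transform gives
\begin{equation*}
e^{2U}=x_1x_2\,y .
\end{equation*}

\textbf{Smoothness.} The function $h$ is convex and $h''-(\xi-\frac1{30})^{-1}$ is smooth. So $G_0+h$ satisfies the Guillemin boundary conditions \cite{Abreu}, and $i\partial\bar\partial u$ is an orbifold K\"ahler form on the blown--up ball in $\hat U$. Moreover $e^{2U}$ vanishes like the squared modulus of a defining function along each of the three toric divisors, where $dw_1\wedge dw_2$ has simple poles. Declaring $e^Udw_1\wedge dw_2$ to have unit length therefore defines a smooth Hermitian metric on $K$.

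In the bundle $E=\R\oplus K^{-1}$, the form $A_1$ is the Chern connection. The form $A_2+iA_3$ is twice the contraction of the tautological $K^{-1}$--valued $(2,0)$--form with the holomorphic field $z_1\partial_1+z_2\partial_2$. Hence (\ref{Eq_Ansatz}) extends smoothly across the divisors and stays definite. It is invariant under conjugation, acting on $E$ by $\mathrm{diag}(-1,1,-1)$. Near $\xi=0.055$ it is the hyperbolic connection. By Lemma~\ref{Lem_Room} we obtain a negative definite connection on $M_{n,k}$.

\textbf{Pinching.} The inverse Hessian of $G_0$ is $H_0=(x_i\delta_{ij}+x_ix_j)$. Its determinant is $x_1x_2(1+x)$ and the sum of its entries is $x(1+x)$. Put $N=H_0(\alpha,\alpha)$ and $W=y(1+h''N)$. Since $H^{-1}=H_0^{-1}+h''\alpha\otimes\alpha$, we have $\det H=(y/W)\det H_0$ and $(y/W)H_0\le H\le H_0$. So (\ref{Eq_lambda}) gives
\begin{equation*}
\frac{1+xy}{(1+x)W}\le\lambda\le\frac1W+x .
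\end{equation*}
Write $x_1=3\theta\xi$ with $0\le\theta\le1$. For $1/30\le\xi\le0.055$ we have $x\le0.092+0.074\theta$ and
\begin{equation*}
W=y+\beta\,\xi y',\qquad\beta=\frac{3/5-4\theta/15+\xi}{14/15+2\xi},\qquad\frac13\le\beta\le\frac{19-7\theta}{30}.
\end{equation*}
The last inequalities are linear in $\theta$, so it is enough to check them at $\theta=0$ and $\theta=1$. By (\ref{Eq_y}), $W\le1.805+0.05y-0.315\theta$. Therefore
\begin{equation*}
\lambda^{-1}\le W\bigl(1+x(1-y)\bigr)\le(1.805+0.05y)\bigl(1+0.092(1-y)\bigr)<2 .
\end{equation*}
On the other hand $W\ge0.95$, because at each point either $y\ge0.99$ or equality holds on the right of (\ref{Eq_y}). Thus $\frac12<\lambda<\frac54$, and (\ref{Eq_lambda}) gives $|\Th|<0.266$.

\begin{thm}\label{Thm_Examples}
For $1\le k\le n$ the compact orbifold $M_{n,k}$ carries an anti--self--dual Einstein metric of negative scalar curvature and no locally symmetric metric. These orbifolds are pairwise non--isomorphic.
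\end{thm}

\begin{proof}
By Lemma~\ref{Lem_IndexBlowup} and the estimate just obtained, Theorem~\ref{Thm_Existence} applies.

The two torus fixed points of $\hat U$ have local groups of orders $9$ and $5$. The vectors $(1,0)$, $\alpha$, $(0,1)$ generate the lattice, so the blown--up ball is simply connected as an orbifold. Hence these groups map trivially to the orbifold fundamental group of $M_{n,k}$, and $M_{n,k}$ is not covered by a manifold. But every compact locally symmetric orbifold is covered by a manifold \cite[Chapter 13]{Thu}.

Finally, $M_{n,k}$ has exactly $k$ points whose local group is dihedral of order $18$, and $2n-k$ points whose local group is dihedral of order $30$.
\end{proof}

\begin{rem}
The metrics are not explicit, but their volumes are. The blow--up removes a triangle of area $1/360$ from the momentum polygon. This lowers $\int\sum F_i\wedge F_i$ by $32\pi^2/(360\cdot30)$. With the normalisation $\Ric=-3g$ we get
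\begin{equation*}
\vol(M_{n,k})=\vol(O_n)-\frac{k\pi^2}{2025}.
\end{equation*}
\end{rem}

\end{document}
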